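\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\bb}{\mathsf b}
\newcommand{\vv}{\mathsf v}
\newcommand{\pp}{\mathsf p}
\newcommand{\PP}{\mathbf P}
\newcommand{\hx}{\hat x}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Blowup for the inhomogeneous Navier--Stokes equations]
{Finite time blowup of strong solutions for the inhomogeneous incompressible Navier--Stokes equations with arbitrary initial velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The three-dimensional inhomogeneous incompressible Navier--Stokes equations are considered with constant viscosity, the usual Laplacian and no external force. It is shown that every nonzero smooth initial velocity produces a singularity in finite time for a suitable initial density, which is bounded and bounded away from zero. For small viscosity $\mu$, the bounds on the density are absolute, the density differs from one only in a ball of radius $O(\mu^{2/3})$, and the singularity appears at a time $O(\mu^{1/3})$. The blowup occurs at the self-similar rate.
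\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for the inhomogeneous incompressible Navier--Stokes equations in three space dimensions:
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\qquad x\in\R^3,\ t>0,\\[1mm]
\partial_t(\rho u)+\dv(\rho u\otimes u)-\mu\Delta u+\nabla p=0,\\[1mm]
\dv u=0,\\[1mm]
\rho(0,x)=\rho_0(x),\quad u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $p$. The viscosity $\mu>0$ is a constant.

For bounded densities, \eqref{INS} has global weak solutions of finite energy \cite{Lions}. Local strong solutions with vacuum were obtained by Choe--Kim \cite{CK}. No regularity of the density is needed for the strong theory. If $\rho_0$ is bounded above and below, there is a unique local strong solution for $u_0\in H^2$ by Danchin--Mucha \cite{DM1}, and for $u_0\in H^1$ by Paicu--Zhang--Zhang \cite{PZZ}. It is global when the velocity is small; see \cite{DM2,HSWZ,PZZ} for results including vacuum and critical norms. The central question has been whether strong solutions are global for general data. Wang--Ye \cite{WY} proved that they are, even with vacuum, when $-\Delta$ is replaced by $(-\Delta)^{\frac12+\frac n4}$ in dimension $n\ge3$, and recorded the case of the Laplacian as an open problem.

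Singularities in incompressible fluids have recently been constructed in several settings. C\'ordoba--Mart\'inez-Zoroa \cite{CM} introduced cascades of instabilities for the forced Euler equations, and the forced inhomogeneous Euler equations are treated in \cite{CLM}. OpenAI \cite{OAI} constructed a singularity for the homogeneous Navier--Stokes equations with a smooth force; see also Lei--Ren \cite{LR}. Alp\"oge--Buckmaster \cite{AB} have announced an unforced singularity with a discretely self-similar profile. That result, which we do not use, would give blowup for \eqref{INS} with $\rho\equiv1$ and particular initial velocities. The goal of this paper is to show that, when the density varies, \emph{every} nonzero smooth initial velocity can be made to blow up, in an arbitrarily short time.

By a strong solution on $[0,T^*)$ we mean a solution with $\rho$ bounded above and below, $u\in C([0,T^*);H^1)$ and $\partial_tu,\nabla^2u,\nabla p\in L^2(0,T;L^2)$ for all $T<T^*$. For a divergence-free field $u_0$ we write $p_0=(-\Delta)^{-1}\dv\dv(u_0\otimes u_0)$. Our main result reads as follows.

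\begin{thm}\label{Th1}
There are absolute constants $c_*,C_*>0$ with the following property. Let $u_0\in H^5(\R^3)$ be divergence-free, and let $x_0$ be a point at which $g:=|\nabla p_0(x_0)|\ne0$. For every sufficiently small $\mu>0$ there is a measurable density $\rho_0$ with
$$C_*^{-1}\le\rho_0\le C_*,\qquad \rho_0(x)=1\quad\text{for }|x-x_0|\ge C_*(\mu^2/g)^{1/3},$$
such that \eqref{INS} has a strong solution on $[0,T^*)$, $T^*=c_*(\mu/g^2)^{1/3}$, which blows up at $T^*$. More precisely, for some $c,C>0$ and all $t$ close to $T^*$,
$$c(T^*-t)^{-\frac14}\le\|\nabla u(t)\|_{L^2}\le C(T^*-t)^{-\frac14},\qquad \|u(t)\|_{L^\infty}\ge c(T^*-t)^{-\frac12}.$$
\end{thm}

A point $x_0$ exists whenever $u_0\ne0$. Otherwise $\dv\dv(u_0\otimes u_0)=0$, and testing with truncations of $|x|^2$ gives $u_0=0$. Dividing $\rho$ and $p$ by $\mu$, we obtain the following.

\begin{cor}
Let $\mu=1$. For every nonzero divergence-free $u_0\in H^5(\R^3)$ and every $T>0$, there is a positive density $\rho_0$, constant outside a ball and with $\sup\rho_0\le C_*^2\inf\rho_0$, for which \eqref{INS} has a strong solution that blows up before time $T$.
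\end{cor}

\begin{rem}
The singularity is caused by the density. For $\rho\equiv1$, the lifespan is bounded below uniformly in $\mu$ \cite{Kato}, and it is infinite if $u_0$ is axisymmetric without swirl \cite{UY}. Theorem \ref{Th1} applies to these velocities as well.
\end{rem}

\begin{rem}
The data belong to the well-posedness class of \cite{DM1,PZZ}, and the solution satisfies the energy equality. For the uniqueness of strong solutions among solutions of finite energy, see \cite{CSV}.
\end{rem}

\begin{rem}
The constant $C_*$ is large and is not computed. We claim no continuity of $\rho_0$, which has structure at all small scales near one point. The theorem does not cover smooth densities, or the dissipations $(-\Delta)^\alpha$ with $1<\alpha<\frac54$.
\end{rem}

Let us describe the main ideas. As long as the fluid has hardly moved, its velocity is close to $-\rho^{-1}\nabla\Pi$, where $\Pi=\int p\,dt$. Thus $\Pi$ is an electric potential in a medium of conductivity $1/\rho$. Light fluid is a wire, heavy fluid is an insulator, and the density can be used to draw a circuit, which the viscosity does not erase. We place copies of one circuit at the scales $\lambda^{-k}$. Each copy passes a unit voltage to the next one, and this is the scaling of \eqref{INS}. The first copy is charged by the pressure gradient of the given flow. In dimension three the $k$-th copy needs the energy $\lambda^{-k}$, so that it is a negligible load for its predecessor.

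There are three difficulties. First, each copy must work faster than the preceding one. Some resistors are therefore filled with thin layers of two slightly different densities. A voltage makes the layers slide, and an exponentially small corrugation then grows by the Kelvin--Helmholtz instability. It becomes significant only during a very short final interval (Lemma \ref{Lel}). Second, the maximum principle prevents a passive circuit from raising a voltage. The key observation is that the growing wave does not only lower the conductance of its resistor. It also turns it into a weak battery. The strength of this battery is
$$B_*=\|\mathbb P\zeta-\sigma\xi\|^2>0,$$
in the notation of Appendix \ref{App}. Many such elements, activated in the right order, form an amplifier (Lemma \ref{Lnet}). Third, a copy must not be charged before its turn. For this reason the circuit is a balanced bridge, which transmits almost nothing until its instabilities have grown (Lemma \ref{Lsh}).

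These ideas give an approximate solution. Its errors are amplified by every copy, so they cannot be controlled by Gronwall's inequality alone. However, an error influences distant parts of the fluid through a harmonic pressure. We insert this influence into the circuit as an additional small source, and determine the circuit, the corrugations and the error by one application of the Schauder--Tychonoff theorem.

The idea of a fluid machine that starts a smaller copy of itself is due to Tao \cite{Tao}. Small seeds amplified by a larger flow are used in \cite{CM,OAI}. Two-scale Euler systems appear in Lions--Masmoudi \cite{LM}, and networks for high contrast media in Borcea--Papanicolaou \cite{BP}. We also use the instability of Meshalkin--Sinai \cite{MS}, the iteration of Grenier \cite{Gr}, and the convexity behind Misio{\l}ek's curvature result for flows of constant pressure \cite{Mi}.

Section \ref{S2} contains the proof of Theorem \ref{Th1}. The spectral facts on the layered flow are proved in the appendix.

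\section{The proof of Theorem \ref{Th1}}\label{S2}

The proof has several steps. We first study the layered flow and one resistor filled with it. We then design the circuit, realize it by a density, and solve the homogenized problem. Finally we correct the homogenized solution to an exact one. We work with $b=1/\rho$ and the rescaled system
\begin{equation}\label{RS}
\partial_tb+\ep v\cdot\nabla b=0,\qquad \partial_tv+\ep v\cdot\nabla v+b\nabla p=\ep^3b\Delta v,\qquad\dv v=0
\end{equation}
for $-1\le t<0$. Throughout,
$$\tau=-t,\qquad q=100,\qquad\Psi(h)=\min\{h^{-2/3},h^{-200}\},\qquad\bar\Psi(h)=\min\{h^{-3/4},h^{-200}\}.$$
The parameters are fixed in the order
$$\kappa,\quad\delta,\quad a_0,\quad\text{the network},\quad N,\quad L,\quad K,\quad\eta_1,\quad\eta,\quad\ep,\quad\mu .$$
Here $N,L,K$ are large, the other numbers are small, and all but $\mu$ are absolute. Until the end of Subsection \ref{Smac}, the constants $c,C$ do not depend on $L$ or on later parameters, while $\hat C$ may depend on all parameters before $\ep$. We write $o(1)$ for a quantity tending to zero as $K\to\infty$, when the later parameters are small enough.

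\subsection{Instability of a layered flow}

Let $\T=(\R/\frac{8\pi}3\mathbb Z)\times(\R/2\pi\mathbb Z)$, with variable $\theta$, mean value $\langle\cdot\rangle$ and $\nabla_\theta=(\partial_1,\partial_2,0)$. For $G(t)\in\R^3$ consider
\begin{equation}\label{cell}
\partial_t\bb+\vv\cdot\nabla_\theta\bb=0,\qquad\partial_t\vv+\vv\cdot\nabla_\theta\vv=\bb(G-\nabla_\theta\pp),\qquad\dv_\theta\vv=0,
\end{equation}
with $\vv\in\R^3$ and $\langle\pp\rangle=0$. Let $\mathbb P_\bb f$ be the divergence-free field of the form $f-\bb\nabla_\theta h$. Then
\begin{equation}\label{KF}
\partial_t\langle\vv\rangle=\K G+F,\qquad\K G:=\langle\mathbb P_\bb(\bb G)\rangle,\qquad F:=-\langle\mathbb P_\bb(\vv\cdot\nabla_\theta\vv)\rangle .
\end{equation}
The symmetric matrix $\K$ is the usual homogenized conductivity of $\bb$.

Put $b_*=1+\kappa\sin\theta_2$. For $G=\dot\phi(t)e_1$, the pair $(b_*,\phi b_*e_1)$ solves \eqref{cell}. With $D=\partial_t+\phi b_*\partial_1$, the linearized equations are
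\begin{equation}\label{lin}
Dr=-b_*'w_2,\qquad Dw=(\dot\phi r-\phi b_*'w_2)e_1-b_*\nabla_\theta\pp,\qquad\dv_\theta w=0 .
\end{equation}
A \emph{wave} is a planar divergence-free field containing only the frequencies $\pm\frac34$ in $\theta_1$. If two waves $\xi,w$ satisfy
\begin{equation}\label{jac}
D\xi=\zeta:=w+\phi b_*'\xi_2e_1,\qquad D\zeta=-b_*\nabla_\theta\pp,
\end{equation}
then $(r,w)=(-b_*'\xi_2,w)$ solves \eqref{lin}. The field $\xi$ is the displacement of the particles. For the scalar product $(f,f')=\langle f\cdot f'/b_*\rangle$, any two solutions of \eqref{jac} obey
\begin{equation}\label{conv}
\frac d{dt}(\xi,\tilde\zeta)=(\zeta,\tilde\zeta).
\end{equation}
Hence $(\xi,\zeta)$ is nondecreasing, and $(\xi,\tilde\zeta)-(\tilde\xi,\zeta)$ is constant.

\begin{lemma}\label{Lsp}
Let $\kappa$ be small and $\phi\equiv1$. There are $\sigma>0$, $A_*\ge0$ and $B_*>0$ such that the following hold for every $l\ge1$.

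{\rm(i)} The flow of \eqref{lin} on $H^l(\T)$ is bounded by $C_le^{\sigma t}$ for $t\ge0$.

{\rm(ii)} On pairs of waves $(\xi,w)$ in $H^l$, the generator of \eqref{jac} is bounded. It has an invariant plane of \emph{unstable modes}, formed by the multiples and $\theta_1$-translates of one smooth pair. They evolve by translation and multiplication by $e^{\sigma t}$. The rest of the spectrum has real part less than $\sigma/2$. The same holds backward in time, which defines the \emph{stable modes}.

{\rm(iii)} On an unstable mode of unit $L^2$ norm, the quadratic parts of $1-\K_{11}$ and of $-F\cdot e_1$ equal $A_*$ and $2\sigma(A_*+B_*)$ respectively.
\end{lemma}

The proof is in Appendix \ref{App}. We also take $\kappa$ so small that the global and the interior $W^{1,q}$ estimates hold for divergence form equations whose measurable coefficients are within $3\kappa$ of the identity. This follows from the Calder\'on--Zygmund inequality by a Neumann series.

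\subsection{The active element}

Let $Q=(0,1)^3$, with variable $y$. Its faces $y_1=0$ and $y_1=1$ are the \emph{electrodes}. Fix concentric cubes $Q'\Subset Q^0\Subset Q^1\Subset Q^2\Subset Q^3\Subset Q$, a cutoff $\chi\in C_c^\infty(Q^0;[0,1])$ equal to $1$ on $Q'$, and $\chi_0\in C_c^\infty(Q')$ with $\int\chi_0^2=1$. Let $\K^0(y)$ be the homogenized conductivity of $\bb_0=1+\kappa\chi(y)\sin\theta_2$. Note that $\K^0e_1=e_1$.

Let $E(t,y)$ be an \emph{incident field} on $Q^0$ which vanishes before some time $t_0<0$. For each $y\in Q^0$ we solve \eqref{cell} with the data $(\bb_0+r_0,0)$ at time $t_0$. The \emph{seed} $r_0$ is a multiple of $\chi_0(y)$ and has mean zero in $\theta$. These problems are coupled through
\begin{equation}\label{self}
G=E-\nabla\psi,\qquad\Delta\psi=\dv\PP\ \text{ in }Q,\qquad\PP=(\K-I)G+F,
\end{equation}
where $\psi=0$ on the electrodes and $\partial_n\psi=0$ on the other faces. The field $\PP$ has compact support in $Q^0$. The \emph{polarization} is
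$$P(t)=\int_{t_0}^t\int_Q\PP\cdot e_1\,dy\,dt' .$$
We consider inputs $E=\dot\phi e_1+\tilde E$, with $\phi=0$ up to $t_0$, $\dot\phi$ continuous on $[t_0,0)$, and
\begin{equation}\label{input}
|\dot\phi(t)|\le K^N\bar\Psi(|t|),\qquad\|\tilde E(t)\|_{H^{20}(Q^0)}\le\eta_1\bar\Psi(|t|).
\end{equation}
The functions $\phi$ carry the topology of locally uniform convergence of $\dot\phi$. Let $-K^N\le t_1\le-K/2$ and $t_2=-K^{-1/2}$. We call $\phi$ \emph{admissible} if
\begin{equation}\label{adm}
\begin{gathered}
\phi>K^{-1}\ \text{ and }\ |\dot\phi|<\delta\phi^2\ \text{ on }[t_1,t_2],\qquad c_0<\phi<c_0^{-1}\ \text{ on }[-\sqrt K,t_2],\\
\int_{t_0}^0|\dot\phi|<K^{1/10},\qquad S_0:=\frac1{|t_1|}\int_{t_0}^{t_1}t^2|\dot\phi|\,dt<\delta S_1,\quad\text{where }S_1:=\int_{t_1}^{t_2}\phi\,dt .
\end{gathered}
\end{equation}

\begin{lemma}\label{Lel}
There are $\delta,a_0,C_0>0$ with the following property. Given $c_0$ and $N$, let $K$ be large and then $\eta_1$ small. To each admissible $\phi$ one can assign a smooth seed $r[\phi]$, bounded and continuous in $\phi$, such that for $r_0=ar[\phi]$, $0\le a\le a_0$, the solution exists up to $t=0$ and satisfies
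\begin{gather}
|\bb-1|\le2\kappa,\qquad\|\bb\|_{H^{20}}+(1+|t|)^{199}\|\vv\|_{H^{20}}\le\hat C,\label{el0}\\
\|F\|_{L^\infty}\le C\min\{K^{1/5},|t|^{-1/2},|t|^{-200}\},\qquad\|\K-\K^0\|_{L^\infty}\le Ce^{-c\min\{|t|,\sqrt K\}},\label{el1}\\
\|F\|_{L^\infty}\le C_0a^2\phi^2+o(1)\quad\text{on }[t_1,t_2],\label{el2}\\
P(t)=-A(t)\phi(t)-B(t)\phi(t_2)+o(1).\label{el3}
\end{gather}
Here $0\le A,B\le C_0a^2$, $A=0$ for $t<-\sqrt K$, and $B=0$ for $t<t_2$. For $t\ge t_2$ both are constant and $B\ge\frac12B_*a^2$. For $t\ge-\sqrt K$ we have $A+B\ge ca^2e^{-C|t|}$. All bounds are uniform in $t_0$, $t_1$ and the input. For $a=0$ admissibility is not needed.
\end{lemma}

\begin{proof}
\emph{Step 1. Structure of the system.} We have $\dv(\K\nabla\psi)=\dv((\K-I)E+F)$. Recall that $\dv(\vv\cdot\nabla\vv')=\dv(\vv'\cdot\nabla\vv)$ for divergence-free fields. By elliptic regularity, $\bb(G-\nabla_\theta\pp)$ is therefore the sum of a linear function of $E$ and a quadratic function of $\vv$. Both are bounded on $H^l(Q^0\times\T)$, $l\ge5$, and depend smoothly on $\bb\in H^l$. The usual energy estimates and local existence theory thus apply.

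Where the seed vanishes, $\bb$ is a translate of $\bb_0$ in $\theta_2$, and $\vv=(g_1\bb,\,g_2/\langle1/\bb\rangle,\,g_3\bb)$ with $g=\int G\,dt$. There $\K=\K^0$ and $F=0$. This settles the case $a=0$.

Assume $\tilde E=0$ until the end of Step 5. It suffices to study $r=\bb-b_*$ and $w=\vv-\phi b_*e_1$ on $Q'\times\T$. In \eqref{self} we may multiply $\K-\K^0$ and $F$ by a cutoff in $C_c^\infty(Q')$ which equals $1$ on the support of $\chi_0$. Since $\langle r\rangle=0$, both $(\K-I)e_1$ and $F$ vanish on states independent of $\theta_1$. By translation invariance they vanish to second order in $(r,w)$. So does $\nabla\psi$, and the linearized system is \eqref{lin}.

On $[t_1,t_2]$ we use the time $s=-\int_t^{t_2}\phi\in[-S_1,0]$ and the unknowns $X=(r,w/\phi)$ and $Y=(\xi,w/\phi)$. Their linear equations differ from those with $\phi\equiv1$ by bounded operators multiplied by $\dot\phi/\phi^2$. Note that $S_1\ge c\sqrt K$. We work in $H^l$ for a large $l$, determined in Step 3 independently of $\delta$.

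\emph{Step 2. Choice of the seed.} Split $Y=Y^u+Y^c$ according to Lemma \ref{Lsp}(ii). Use the $L^2$ norm for $Y^u$, and for $Y^c$ an equivalent $H^l$ norm in which the unperturbed flow grows at most like $e^{\sigma s/2}$. With a suitable $C'$ and small $\delta$,
\begin{equation}\label{cone}
\Big|\frac d{ds}|Y^u|-\sigma|Y^u|\Big|\le C\delta|Y|,\qquad\frac d{ds}\big(|Y^c|-C'\delta|Y^u|\big)\le\frac{2\sigma}3\big(|Y^c|-C'\delta|Y^u|\big).
\end{equation}
Let $Y^-$ be the solution of \eqref{jac} which at time $t_2$ is a positive multiple of a fixed stable mode, normalized by $|Y^-(t_1)|=1$. By \eqref{cone} in reversed time, $Y^-(t_1)$ is within $C\delta$ of a stable mode, and $|Y^-(t_2)|\le Ce^{-(\sigma-C\delta)S_1}$. A stable mode has $(\xi,\zeta)=-\sigma\phi\|\xi\|^2$. Consequently
\begin{equation}\label{neg}
(\xi^-,\zeta^-)(t_1)\le-c\phi(t_1).
\end{equation}

For $t\le t_0$ every solution of \eqref{jac} has the form $\xi=\xi_\infty+tw_\infty$, $w=w_\infty$. For $t\le t_1$, the logarithmic derivative of $\|\xi-tw\|_{H^l}+|t_1|\|w\|_{H^l}$ is bounded in absolute value by $C(|t\phi|+t^2|\dot\phi|)/|t_1|$. The same is true in $L^2$. Hence the map $(\xi_\infty,w_\infty)\mapsto Y(t_1)$ and its inverse are bounded in these spaces by $\Xi=K^Ce^{CS_0}$. By \eqref{conv}, solutions with $w_\infty=0$ have $(\xi,\zeta)\ge0$. Comparing with \eqref{neg}, we get $\|w_\infty^-\|_{L^2}\ge c/\Xi$.

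Let $Y$ be the solution with $\xi_\infty=w^-_\infty$ and $w_\infty=0$. Its conserved pairing with $Y^-$ equals $\|w_\infty^-\|^2$. The pairing of a stable mode with any $Y^c$ vanishes, because for constant $\phi$ it is conserved and tends to zero. Evaluating at $t_2$ gives $|Y^u(t_2)|\ge c\,\Xi^{-2}e^{(\sigma-C\delta)S_1}$. We divide $Y$ by $|Y^u(t_2)|$ and set $r[\phi]=-\chi_0b_*'\xi_{\infty}\cdot e_2$. Since $S_0<\delta S_1$, the seed and $Y(t_1)$ are at most $e^{-0.95\sigma S_1}$ in $H^l$. We integrate the second inequality in \eqref{cone} forward and the first one backward. This gives
\begin{equation}\label{mode}
Y(s)=\omega(s)\big(Y_*(s)+O(\delta)\big)+O\big(e^{-\sigma S_1/5}e^{2\sigma s/3}\big),\qquad\omega(s)=e^{(\sigma+O(\delta))s},
\end{equation}
where $Y_*(s)$ is an unstable mode of unit norm. Let $X_{\rm lin}$ be the solution of \eqref{lin} corresponding to $a\chi_0Y$.

\emph{Step 3. The nonlinear solution up to $t_2$.} For $t\le t_1$, the $H^l$ energy estimates are
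$$\frac d{dt}\|r\|\le C|\phi|\|r\|+C\|w\|,\qquad\frac d{dt}\|w\|\le C(|\phi|+\|w\|)\|w\|+C|\dot\phi|\|r\| .$$
Thus $Z=\|r\|+C'|t|\|w\|$, with $C'$ large, satisfies $\dot Z+\|w\|\le C(|\phi|+|t\dot\phi|)Z$ as long as it is small. The coefficient has integral at most $CS_0$. The same estimate applies in $H^{l-1}$ to the difference from the linear solution, with a quadratic source. With $\varsigma=ae^{-0.9\sigma S_1}$, we obtain $Z\le\varsigma$ for $t\le t_1$, and $\|(X-X_{\rm lin})(t_1)\|\le\varsigma^2$.

On $[-S_1,0]$ we follow Grenier \cite{Gr}. By Lemma \ref{Lsp}(i), the linear propagator is bounded by $Ce^{1.1\sigma(s-s')}$, with the loss of at most one derivative. Let $X^{(1)}$ be the linear solution with the data $X(t_1)$. Then $\|X^{(1)}-X_{\rm lin}\|\le Ca^2e^{4\sigma s/3}$ and $\|X^{(1)}\|\le Cae^{2\sigma s/3}$. Let $X^{(n+1)}$ solve the linear system with the same data, the nonlinear terms being evaluated at $X^{(n)}$. Since $\frac43>1.1$, induction gives
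$$\|X^{(n+1)}-X^{(n)}\|\le C_n(ae^{2\sigma s/3})^{n+1},$$
with two derivatives lost in each step. The $H^{21}$ energy estimate for $X-X^{(n)}$ has a growth rate independent of $n$, as long as $\|X\|_{H^{21}}+\|X^{(n)}\|_{H^{22}}\le1$. Fix $n$ so that $\frac23\sigma(n+1)$ exceeds this rate. This determines $l$. For small $a_0$, a continuity argument yields
\begin{equation}\label{nl}
\|X-X_{\rm lin}\|_{H^{21}}\le Ca^2e^{4\sigma s/3}\qquad\text{on }[-S_1,0].
\end{equation}
Here $\|F\|\le C\phi^2\|X\|^2$. For $t\le t_1$ we have $\|w\|\le K^C\varsigma|t|^{-199}$ and $\|F\|\le C(|\phi|+\|w\|)\|w\|$. This proves \eqref{el0}--\eqref{el2} for $t\le t_2$.

\emph{Step 4. The polarization up to $t_2$.} We have $\dot P=\int((\K-I)e_1\cdot G+F\cdot e_1)\,dy$. The times before $t_1$ contribute $o(1)$. After $t_1$ we have $\|G\|\le C(\delta+a^2)\phi^2$. By \eqref{mode}, \eqref{nl} and Lemma \ref{Lsp}(iii),
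\begin{equation}\label{Pint}
-P=2\sigma(A_*+B_*)a^2\int_{-S_1}^s\omega^2\phi\,\big(1+O(\delta+a)\big)\,ds'+o(1).
\end{equation}
This is $o(1)$ for $t\le-\sqrt K$. On $[-\sqrt K,t_2)$ we define $A$ as the main term divided by $\phi(t)$. The asserted bounds on $A$ follow from $|d\log\phi/ds|\le\delta$. At $t_2$, the main term is $a^2(A_*+B_*+O(\delta+a))\phi(t_2)$.

\emph{Step 5. The last interval.} On $[t_2,0]$ the energy estimates and $\int|\dot\phi|<K^{1/10}$ give
$$\|\vv\|_{H^{21}}\le CK^{1/10},\qquad\|F\|_{L^\infty}\le CK^{1/5},\qquad\|\bb(t)-\bb(t_2)\|_{H^{20}}\le CK^{-2/5}.$$
Let $1-A$ be the conductance between the electrodes of $Q$ for the coefficient $\K(t_2)$. Then $A\ge0$, because $\K_{11}\le1$. Moreover
$$A=\int_Q(1-\K_{11})\,dy+O(a^4)=a^2\big(A_*+O(\delta+a)\big).$$
By \eqref{self}, $\dot P=-(A+O(K^{-2/5}))\dot\phi+O(K^{1/5})$. Hence $P(t)=P(t_2)-A(\phi(t)-\phi(t_2))+o(1)$. This is \eqref{el3}, with $B=a^2(B_*+O(\delta+a))$.

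Finally, let $\tilde E\ne0$. We estimate the difference from the solution just found in $H^{20}$, using the quantity $Z$ with the weight $1+|t|$. The coefficients are integrable by \eqref{input}. So $\bb$ changes by at most $C_K\eta_1$, and $\vv$ by at most $C_K\eta_1(1+|t|)^{-199}$. As $F$ is quadratic in $\vv$, all the conclusions persist for small $\eta_1$.
\end{proof}

We decrease $a_0$ so that $C_0a_0^2\le\frac14$ and $C_0C_1a_0^2\le\frac\delta4$, where $C_1$ is the absolute constant in \eqref{R1} below.

\subsection{A balanced amplifier}

A \emph{network} is a finite connected graph with two input vertices and two output vertices. Each oriented edge $\alpha$ has a conductance $c_\alpha>0$. Given potentials at the vertices and polarizations $P_\alpha$, the edge has a voltage $\phi_\alpha$, which is the drop of the potential along it, and carries the current $c_\alpha(\phi_\alpha+P_\alpha)$. Kirchhoff's law says that the net current at a vertex is zero.

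Suppose that the edges $1,\dots,M$ are declared \emph{active}, and let $A_j,B_j\in[0,\frac14]$. We define the \emph{states} $n=0,\dots,M$ successively. In each of them the input voltage is $1$, and Kirchhoff's law holds except at the inputs. In state $n$,
$$P_j=-A_j\phi_j-B_j\phi_j^*\qquad(1\le j\le n),$$
where $\phi_j^*$ is the voltage of the edge $j$ in state $j$. All other polarizations vanish.

\begin{lemma}\label{Lnet}
There are a network and $c_0>0$ such that, for all $A_j,B_j\in[0,\frac14]$, the following hold in state $n$.

{\rm(i)} $4c_0\le\phi_j\le(4c_0)^{-1}$ for every active edge $j\ge n$.

{\rm(ii)} The output voltage lies between $c_0\Sigma$ and $\Sigma/c_0$, where $\Sigma=\sum_{j\le n}(A_j+B_j)$.

{\rm(iii)} If $n=M$ and all $B_j\ge B_0:=\frac12B_*a_0^2$, the output voltage is at least $2$.
\end{lemma}

\begin{proof}
Give the inputs the potentials $0$ and $1$, and denote a vertex and its potential by the same letter. A \emph{ladder} on an existing vertex $y$ consists of new vertices $z_1,\dots,z_{n_0}$. The vertex $z_i$ is joined to $y$ by a passive edge and to $z_{i-1}$ by an active edge, where $z_0$ is the input of potential $0$. We build $n_1$ ladders. The first is on the input of potential $1$, and each further one is on the last vertex of the preceding ladder. The two edges created with the $\nu$-th new vertex have the conductance $\vartheta^\nu$. The active edges are numbered ladder by ladder, and within a ladder \emph{from $i=n_0$ down to $i=1$}.

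The first output is the last vertex. Let $z\in(0,1)$ be its potential in state $0$. The second output is a new vertex joined to the inputs by the conductances $z$ and $1-z$, so that its potential is always $z$.

Divide Kirchhoff's law at the $\nu$-th vertex by $\vartheta^\nu$. The resulting system is triangular and invertible at $\vartheta=0$. Hence all potentials are smooth in $(\vartheta,A_j,B_j)$ up to $\vartheta=0$. The output voltage vanishes when $\Sigma=0$, so it differs from its value at $\vartheta=0$ by $O(\vartheta\Sigma)$. It suffices to treat $\vartheta=0$, with $3$ in place of $2$ in (iii).

In one ladder write $z_i=(1-2^{-i}\omega_i)y$, so that $\omega_0=1$. If the edges up to $z_i$ are unpolarized, then $\omega_i=1$ and $z_i-z_{i-1}=2^{-i}y$. By our numbering, the edge from $z_i$ to $z_{i-1}$ therefore has $\phi^*=2^{1-i}y/(2-A-B)$. Once it is polarized, Kirchhoff's law reads
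$$(2-A)\omega_i=2(1-A)\omega_{i-1}-\tilde B,\qquad\tilde B=\frac{2B}{2-A-B}\in[B,2B].$$
Equivalently, $(2-A)(1-\omega_i)=2(1-A)(1-\omega_{i-1})+A+\tilde B$. So $1-\omega_{n_0}$ is comparable to the sum of $A+B$ over the polarized edges of the ladder. This proves (i) and (ii).

If all $B_j\ge B_0$, then $\omega_i\le\max\{\omega_{i-1},0\}-B_0/2$. Taking $n_0>1+2/B_0$, we get $\omega_{n_0}\le-B_0/2$. Each ladder then multiplies the potential by at least $1+2^{-n_0-1}B_0$, and (iii) follows for large $n_1$.
\end{proof}

\subsection{The medium and its elliptic estimates}

Put $\lambda=K^{M/2}$, $\ell_k=\lambda^{-k}$ and $U_k=\{|x|_\infty<\ell_k\}$. The $k$-th \emph{cage} is $2U_k\setminus\overline{U_k}$. It consists of the \emph{belt}, where $|x_1|<\ell_k/2$, and two \emph{caps}.

For $k\ge1$, the $k$-th \emph{generation} is a copy of the network of Lemma \ref{Lnet}, built in $U_k$ as follows. Its edges are cubes of a common side $c\ell_k$, parallel to the axes, with disjoint closures in $U_k\setminus\frac12\overline{U_k}$. We count the $k$-th belt as one more edge, joining the inputs. Its vertices are \emph{wires}. These are connected polyhedral Lipschitz domains with disjoint closures, which meet the edges exactly in the appropriate electrodes and form with them a Lipschitz set. The two input wires contain the caps of cage $k$. The two output wires contain the caps of cage $k+1$, and are the input wires of generation $k+1$. All generations are dilates of each other. The input wires of generation $1$ are continued outward to contain the caps of cage $0$.

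Let $b_\eta=\eta^{-1}$ on the wires, $b_\eta=c_\alpha$ on the cube of the edge $\alpha$, $b_\eta=1$ on the belts and outside $2U_0$, and $b_\eta=\eta$ elsewhere. Choose $\bar b$, smooth away from $0$, with $b_\eta\le\bar b\le\eta^{-1}$ and $\bar b(x/\lambda)=\bar b(x)$ in $U_1$. We require that $\bar b=b_\eta$ outside a neighborhood of the interfaces whose relative thickness and relative volume are at most $\eta^{10}$ in each generation.

The active cubes of generation $k$ are labelled $Q_j=x_j+d_jQ$, $(k-1)M<j\le kM$, in the order of Lemma \ref{Lnet}. Their subcubes are $Q_j^0,\dots,Q_j^3$, and their conductivities are $c_j$. Put $T_j=K^{-j}$, so that $T_{kM}=\ell_k^2$. The \emph{local variables} on $Q_j$ are given by
\begin{equation}\label{loc}
x=x_j+d_jy,\quad t=T_jt',\quad b=c_j\bb,\quad v=c_jd_j^{-1}\vv,\quad-\nabla p=(d_jT_j)^{-1}G .
\end{equation}
We also write $\K^0$ for the coefficient equal to $c_j\K^0(y)$ on each $Q_j^0$ and to $\bar b$ elsewhere. Let $\|p\|_U^2=\int_U\bar b|\nabla p|^2$. The potential of $p$ at a vertex is its mean over the wire.

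\begin{lemma}\label{Llump}
Let $k\ge1$, and let $\PP$ be supported in the cubes $Q_j^3$. Suppose that $-\bar b\nabla p+\PP$ is divergence-free in $2U_{k-1}$ and that
$$\int_{2U_{k-1}}\big(\bar b|\nabla p|^2+|\PP|^2/\bar b\big)\le\ell_k .$$
Then the following hold up to errors which tend to zero with $\eta$, uniformly in $k,p,\PP$.

{\rm(i)} Kirchhoff's law holds at the vertices of generation $k$ other than the inputs. The polarizations are $P_j=(c_jd_j^2)^{-1}\int_{Q_j}\PP\cdot e_1$, and the edges of generation $k+1$ enter with conductances smaller by the factor $\lambda^{-1}$.

{\rm(ii)} If $\PP$ is supported in the cubes $Q_j^0$, then in generation $k$ the incident field $-\nabla_yp+\nabla_y\psi$ equals $\phi_je_1$ in $H^{20}(Q^0)$. Here $\psi$ is defined from $d_j\PP/c_j$ as in \eqref{self}.
\end{lemma}

\begin{proof}
Rescale to $\ell_k=1$. On each wire, $p$ minus its mean tends to zero in $H^1$, and hence on the electrodes. By the Cauchy--Schwarz inequality, $\bar b\nabla p$ tends to zero in $L^1$ on the set $\{b_\eta=\eta\}$, and so does $(\bar b-b_\eta)\nabla p$ on the edges. Therefore
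$$\sum_\alpha\int_{\text{edge }\alpha}(-b_\eta\nabla p+\PP)\cdot\nabla\varphi\longrightarrow0$$
for every Lipschitz function $\varphi$ supported in $U_k$ and constant on each wire. For (i), take $\varphi$ equal to $1$ on one wire, zero on the others, and affine on each edge. For (ii), take $\varphi$ vanishing on all wires and on all edges but $Q_j$. Every weak limit of $p-\psi$, modulo constants, is then harmonic in $Q_j$, constant on the electrodes, and satisfies the Neumann condition on the other faces. So it is affine. As $p-\psi$ is harmonic in $Q_j^3$, the convergence is smooth on $Q_j^0$.
\end{proof}

Let $\Phi_k$ be the input voltage of generation $k$. Let $V_k$ and $P_k^*$ be the largest absolute values of its voltages and of its polarizations. The network is balanced, by Lemma \ref{Lnet}(ii) with $n=0$. So Kirchhoff's laws give
\begin{gather*}
|\Phi_{k+1}|\le CP_k^*+C\lambda^{-1}(V_{k+1}+P_{k+1}^*),\\
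V_{k+1}\le C(|\Phi_{k+1}|+P^*_{k+1})+C\lambda^{-1}(V_{k+2}+P^*_{k+2}).
\end{gather*}
For large $K$ it follows that
\begin{equation}\label{rec}
V_{k+1}\le C(P_k^*+P_{k+1}^*+P_{k+2}^*)+C\lambda^{-1}V_{k+2}.
\end{equation}

\begin{lemma}\label{Lsh}
Let $\eta$ be small and $k\ge1$. Suppose that $|\K-\K^0|\le\lambda^{-3000}\bar b$ and $\dv(\K\nabla p)=0$ in $U_k$. Then $\|p\|_{U_{k+4}}\le\lambda^{-2400}\|p\|_{U_k}$.
\end{lemma}

\begin{proof}
Replacing $\K$ by $\K^0$, with the same boundary values, changes $p$ by at most $C\lambda^{-3000}\|p\|_{U_k}$. By scaling, it suffices to take $k=1$, $\K=\K^0$, $\|p\|_{U_1}=1$, and to prove that $\|p\|_{U_5}\to0$ as $\eta\to0$.

Apply Lemma \ref{Llump} with $\PP=-(\K^0-\bar b)\nabla p$, whose first component vanishes. Along a subsequence, the voltages of all generations $i\ge3$ converge. The limits satisfy $V_{i+1}\le C\lambda^{-1}V_{i+2}$ by \eqref{rec}, and $V_i\le C\lambda^{i/2}$ by the energy bound. Hence $V_i=0$ for $i\ge4$. After subtracting a constant, $p$ tends to zero weakly in $H^1$ on the wires and edges of generations $4$ and $5$. Indeed, on an edge the limit solves the mixed boundary problem with zero data.

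The function $\sqrt\eta\,p$ is bounded in $H^1(U_1)$. Its weak limit is harmonic in the insulating region between the cages $4$ and $5$, and vanishes on the boundary of this region. So it vanishes there. Let $\varphi$ be a Lipschitz function which is $0$ outside $U_4$ and on the input wires of generation $4$, and is $1$ on its other wires and on $2U_5$. Caccioppoli's inequality gives
$$\|p\|_{U_5}^2\le C\int\bar b\,p^2|\nabla\varphi|^2 .$$
The wires do not contribute. The edges and the insulator contribute terms tending to zero, by Rellich's theorem. So does the set $\{\bar b\ne b_\eta\}$, since $\bar b\le\eta^{-1}$ and $\|p\|_{L^6}^2=O(\eta^{-1})$.
\end{proof}

For $0\le\varrho\le1$ and $n\in\{100,200\}$, define
$$\hx=|x|+\varrho\sqrt\tau,\qquad m_{n,\varrho}(t,x)=\frac1{(1+|x|)\hx^3}\min\Big\{\Big(\frac\tau{\hx^2}\Big)^{-2/3},\Big(\frac\tau{\hx^2}\Big)^{-n}\Big\}.$$
We write $|f|_U$ for the $L^q$ mean of $f$ over a set $U$, and $|f|_{t,x}$ when $U=B(x,\hx/4)$.

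\begin{lemma}\label{Lw}
Fix $t\in[-1,0)$. Let $\K$ be symmetric, uniformly elliptic, and equal to $I$ for $|x|\ge4$. Suppose that on each ball $B(x,\hx/D)$ it is within relative distance $3\kappa$ of a constant scalar. Suppose also that, whenever $D\varrho\sqrt\tau\le\ell_k\le\sqrt\tau/\lambda$, all solutions of $\dv(\K\nabla p)=0$ in $U_k$ satisfy
\begin{equation}\label{dec}
\int_{U_{k+4}}\K\nabla p\cdot\nabla p\le\lambda^{-4600}\int_{U_k}\K\nabla p\cdot\nabla p .
\end{equation}
If $|f|_{t,x}\le m_{n,\varrho}$ for all $x$, then the solution $\pi\in\dot H^1$ of $\dv(\K\nabla\pi)=\dv f$ satisfies $|\nabla\pi|_{t,x}\le\hat Cm_{n,\varrho}$. The constant depends only on $D$, $\lambda$ and the ellipticity.
\end{lemma}

\begin{proof}
Split $\R^3$ into the ball $|x|\le\varrho\sqrt\tau$ and dyadic shells. Suppose that $f$ is supported in one piece, on which $\hx$ is comparable to $R$, and has $L^q$ mean $1/R$ there. Stampacchia's estimate gives $|\pi|\le\hat C$. The Green function is comparable to $|x-y|^{-1}$ \cite{LSW}, and $\pi$ is harmonic with zero flux for large $|x|$. Hence
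$$|\pi(x)|\le\hat C\,\frac R{|x|}\cdot\frac{1+R}{1+|x|}\qquad\text{for }|x|\ge R .$$
For $\hx\le R_1=\min\{R,\sqrt\tau\}$, iteration of \eqref{dec} bounds the oscillation of $\pi$ on $B(0,2\hx)$ by $\hat C(\hx/R_1)^{500}$. The interior $W^{1,q}$ estimate turns these bounds into the same bounds for $\hx|\nabla\pi|_{t,x}$.

At fixed time, $\hx m_{n,\varrho}$ behaves like $\hx^{2n-2}$ up to $\hx=\sqrt\tau$, and like $|x|^{-2/3}(1+|x|)^{-1}$ beyond. The contributions of the pieces therefore form convergent geometric series.
\end{proof}

We put $m_0=m_{200,0}$.

\subsection{The homogenized cascade}\label{Smac}

The circuit is driven by a uniform pressure gradient at infinity. Consider the complement of $\overline{U_0}$ and of the caps of cage $0$. In it, take the harmonic function asymptotic to $-\gamma x_1$ which is constant with zero net flux on each cap, and satisfies the Neumann condition on the rest of the boundary. We fix $\gamma\ne0$ so that the voltage between the caps is $1$. This is possible. Indeed, the solution is odd in $x_1$. If it vanished on the caps, it would have one sign for $x_1>0$, and Hopf's lemma would give a nonzero flux.

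Let $\varphi_\infty$ be a smooth function and $e_\infty$ a smooth divergence-free field, which vanish for $|x|\le5$ and equal $x_1$ and $e_1$ for $|x|\ge6$. Put
$$F_0=\gamma(\nabla\varphi_\infty-e_\infty),\qquad v^e=\gamma(t+1)e_\infty,\qquad t_j^+=-T_j/\sqrt K .$$
For a generation $k\ge2$, let $T^{(k)}=T_{(k-2)M+1}$ be the longest time scale of the preceding generation. For an element of generation $k$, the local times $t_0$, $t_1$, $t_2$ of Lemma \ref{Lel} correspond to
$$t=-1,\qquad t=-LT^{(k)}\quad(t=-1+1/L\ \text{ if }k=1),\qquad t=t_j^+ .$$
The local time $-\sqrt K$ corresponds to $t_{j-1}^+$.

Let $\mathcal X$ be the convex set of families $\mathcal E=((\phi_j,\tilde E_j)_{j\ge1},(a_k)_{k\ge1})$ such that $0\le a_k\le a_0$ and, in local variables, \eqref{input} holds and
\begin{equation}\label{input2}
|\dot\phi_j|+\|\tilde E_j\|_{H^{20}}\le\hat C_0\Psi(|t'|).
\end{equation}
Choose continuous functions $h_j(\phi)\in[0,1]$ which vanish if $\phi$ is not admissible, and equal $1$ if all inequalities in \eqref{adm} hold with a factor $2$ to spare. Given $\mathcal E$, we solve the element $j$ of generation $k$ by Lemma \ref{Lel} with $a=a_kh_j(\phi_j)$. This gives $\bb_j,\vv_j,\pp_j,\K_j,F_j$. Let $\K=c_j\K_j$ and $F=c_j(d_jT_j)^{-1}F_j$ on $Q_j^0$, and let $\K=\bar b$, $F=0$ elsewhere.

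Let $H$ be any field supported in the sets $Q_j^3\setminus Q_j^2$ such that
\begin{equation}\label{H}
|\nabla^nH|\le\ep^{1/2}|x|^{-n}m_0\qquad(n\le10).
\end{equation}
Define $p^F,p^H\in\dot H^1$, the pressure $\bar p$ and the divergence-free velocity $\bar v$ by
\begin{gather*}
\dv(\K\nabla p^F)=\dv(F_0+F),\qquad\dv(\K\nabla p^H)=\dv H,\\
\bar p=-\gamma\varphi_\infty+p^F+p^H,\qquad\bar v=\int_{-1}^t(-\K\nabla\bar p+F+H)\,dt' .
\end{gather*}
Let $\phi_\alpha^{\rm new}$ and $\Phi_k$ denote the voltages of $\int_{-1}^tp^F$. Write the incident field of $\bar p$ on $Q_j^0$, defined through \eqref{self} and \eqref{loc}, as $\dot\phi_j^{\rm new}e_1+\tilde E_j^{\rm new}$. Let $a_k^{\rm new}$ be the point of $[0,a_0]$ nearest to $a_k+1-\Phi_{k+1}(t_{kM}^+)$. This defines $\mathcal E^{\rm new}$.

\begin{lemma}\label{Lmac}
The parameters and $\hat C_0$ can be chosen so that $\mathcal E^{\rm new}\in\mathcal X$ and
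\begin{equation}\label{pb}
|\nabla^{n+1}(p^F+p^H)|\le\hat C|x|^{-n}m_0\qquad(n\le4)
\end{equation}
for all $\mathcal E\in\mathcal X$ and all $H$ as above. If $\mathcal E^{\rm new}=\mathcal E$, then $\bar v=c_jd_j^{-1}\langle\vv_j\rangle$ on each $Q_j^0$, and
\begin{equation}\label{unit}
|\Phi_k(t)-1|\le\tfrac12\qquad\text{for all }k\ge1\text{ and }\tau\le\ell_k^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Invariance of $\mathcal X$.} By \eqref{el1}, the part of $\bar b^{-1/2}F$ in generation $k$ has $L^2$ norm at most $K^C\ell_k^{-3/2}(1+\tau/\ell_k^2)^{-200}$. Also, Lemma \ref{Lsh} applies to $\K(t)$ in $U_k$ whenever $\ell_{k-1}^2\le\tau$. We use the energy estimate for each source, and Lemma \ref{Lsh} between the source and generation $k$. Summing, we find
\begin{equation}\label{R3}
\|p^F(t)\|_{2U_{k-1}}\le K^C\ell_k^{-3/2}\bar\Psi(\tau/\ell_k^2),
\end{equation}
where the exponent $C$ depends only on $M$. We fix $N\ge3M$ so large that \eqref{R3} implies the first bound in \eqref{input} for $\phi_j^{\rm new}$.

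Lemma \ref{Lw} and interior regularity give \eqref{pb} and \eqref{input2}. The constants do not depend on $\hat C_0$, because Lemma \ref{Lel} does not use \eqref{input2}. This fixes $\hat C_0$. The contribution of $p^F$ to $\tilde E_j^{\rm new}$ is at most $\frac12\eta_1\bar\Psi$ for small $\eta$, by \eqref{R3} and Lemma \ref{Llump}(ii). That of $p^H$ is at most $\hat C\ep^{1/2}\Psi$. So $\mathcal E^{\rm new}\in\mathcal X$.

From now on let $\mathcal E^{\rm new}=\mathcal E$. By uniqueness in \eqref{self}, the field $G$ of each element is $-\nabla\bar p$ in local variables. The formula for $\bar v$ then follows from \eqref{KF}.

\emph{Step 2. Bounds independent of $K$.} Let $p_i$ be the part of $p^F$ produced by $F_i$, $i\ge0$. For $i\ge1$, the energy estimate and harmonicity in $Q_i^3\setminus Q_i^0$ bound its oscillation on $\partial Q_i^1$ by an absolute multiple of $T_i^{-1}\|F_i\|_{L^\infty}$. By the maximum principle, the same bound holds outside $Q_i^1$. For $i=0$ we argue in the same way inside the sphere $|x|=\frac92$. With Caccioppoli's inequality we obtain, for all edges $\alpha$ and all $j$,
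\begin{equation}\label{R1}
|\partial_t\phi_\alpha|+\|\nabla_yp^F\|_{L^2_y(Q_j^0)}\le C_1\sum_{i\ge0}T_i^{-1}\|F_i\|_{L^\infty}\le\frac C\tau ,
\end{equation}
where $C_1$ is absolute. If $F_i$ lies $n$ generations after $\alpha$, the energy estimate improves its contribution to $\partial_t\phi_\alpha$ by the factor $C\lambda^{-n/2}$.

Let $\alpha$ belong to generation $k\ge2$, and put $T=T^{(k)}$. We claim that
\begin{equation}\label{tail}
|\partial_t\phi_\alpha|\le CT^{-1}(\tau/T)^{-6}\qquad\text{for }\tau\ge T .
\end{equation}
For $\tau\ge K^NT$ this follows from \eqref{R3}. For the other $\tau$, apply Lemma \ref{Llump} to $p^F(t)$ with $\PP=-(\K-\bar b)\nabla p^F+F$. Since $(\K^0-\bar b)e_1=0$, the bounds \eqref{el1} and \eqref{R1} give $P_i^*\le CT^{-1}(\tau/T)^{-6}$ for all $i\ge k-1$. We iterate \eqref{rec} a fixed number of times and bound the last voltage by \eqref{R1}. This proves \eqref{tail}.

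Integrating \eqref{R1} with its improvement for $\tau\le T$, and \eqref{tail} for $\tau\ge T$, we obtain for every edge of every generation $k\ge1$
\begin{equation}\label{var}
\int_{-1}^0|\partial_t\phi_\alpha|\,dt\le C,\qquad\int_{t_{kM}^+}^0|\partial_t\phi_\alpha|\,dt=o(1).
\end{equation}
For $k=1$ only \eqref{R1} is needed.

\emph{Step 3. Reduction to the network.} Apply Lemma \ref{Llump} to $\int_{-1}^t\bar p$. Up to $o(1)$, its polarizations are given by \eqref{el3}. By \eqref{var}, all voltages and polarizations are bounded. So the current drawn from generation $k$ by generation $k+1$ is $O(\lambda^{-1})$. Up to $o(1)$, each generation therefore obeys the laws of the isolated network with the input voltage $\Phi_k(t)$. The argument of Lemma \ref{Llump}, applied outside $U_0$, and the choice of $\gamma$ give
\begin{equation}\label{P1}
\Phi_1(t)=t+1+o(1).
\end{equation}

\emph{Step 4. Induction on the generations.} We prove, uniformly in $k$, that
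\begin{gather}
\Phi_k=1+o(1)\qquad\text{for }t\ge t_{(k-1)M}^+,\label{I1}\\
\Phi_k\ge ce^{-C\tau/T^{(k)}}-o(1)\qquad\text{for }\tau\le LT^{(k)},\ k\ge2.\label{I2}
\end{gather}
For $k=1$, \eqref{P1} gives \eqref{I1} and replaces \eqref{I2}. Assume these statements for $k$. Before $t^+_{(k-1)M}$, the voltages of generation $k$ are $\Phi_k(t)$ times those of state $0$, up to $o(1)$. If $j=(k-1)M+n$ and $t_{j-1}^+\le t\le t_j^+$, they are those of state $n$ with the current values of $A$ and $B$, up to $o(1)$. This follows from \eqref{el3} by induction on $n$.

We now check \eqref{adm}, with a factor $2$ to spare, for each element $j$ of generation $k$. The bounds on $[-\sqrt K,t_2]$ come from Lemma \ref{Lnet}(i), and the bound on $\int|\dot\phi_j|$ from \eqref{var}. By \eqref{I2} or \eqref{P1}, we have $\phi_j\ge c(L)>0$ on $[t_1,t_2]$. On this interval, \eqref{R1}, \eqref{el1} and \eqref{el2} give in local time
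$$|\dot\phi_j|\le C_1C_0a_0^2\phi_j^2+CK^{-4/5}+o(1)\le\tfrac\delta2\phi_j^2 .$$
For $k\ge2$ we have $S_1\ge cT^{(k)}/T_j$ by \eqref{I2}, and $S_0\le CL^{-4}T^{(k)}/T_j$ by \eqref{tail}. For $k=1$ we have $S_1\ge c/T_j$ and $S_0\le C/(LT_j)$. We fix $L$ so that $S_0\le\frac\delta2S_1$. Thus $h_j(\phi_j)=1$, and all elements of generation $k$ have the amplitude $a_k$.

Put $\Phi=\Phi_{k+1}(t_{kM}^+)$. Since $a_k^{\rm new}=a_k$, the inequality $\Phi>1$ forces $a_k=0$, and then $\Phi=o(1)$. The inequality $\Phi<1$ forces $a_k=a_0$, and then $\Phi\ge2-o(1)$ by Lemma \ref{Lnet}(iii). Hence $\Phi=1$ exactly, so that no error accumulates in the induction. As $\Phi_{k+1}$ is a sum of voltages of generation $k$, \eqref{var} gives \eqref{I1} for $k+1$. The upper bound in Lemma \ref{Lnet}(ii) gives $a_k\ge c$. The lower bound there, together with $A+B\ge ca^2e^{-C|t'|}$ for the first element of generation $k$, gives \eqref{I2} for $k+1$. This completes the induction and proves \eqref{unit}.
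\end{proof}

\subsection{The approximate solution and linear estimates}

All parameters before $\ep$ are now fixed, and constants may depend on them. From here on,
$$\hx=|x|+\ep^{1/10}\sqrt\tau,\qquad m=m_{100,\,\ep^{1/10}},\qquad\Omega_n=\{(t,x):|x|>n\ep^{1/10}\sqrt\tau\},$$
$$m^\sharp=\int_{-2}^tm\,dt',\qquad m_0^\sharp=\int_{-2}^tm_0\,dt',\qquad\Theta=\min\{1,\tau+|x|^2\},\qquad\Theta'=m^\sharp/m .$$
The ratio $\Theta'$ is comparable to $\tau$, to $(\tau|x|)^{2/3}$ and to $\tau^{2/3}$ in the regions $|x|^2\le\tau$, $\tau\le|x|^2\le1$ and $|x|\ge1$ respectively. In each region one checks that
\begin{equation}\label{wts}
\begin{gathered}
c\tau\le\Theta'\le C\Theta,\qquad m^\sharp+(\hx^2/\Theta')^{3/q}m^\sharp\le Cm^{1/3},\\
m_0+|x|^{-2}m_0^\sharp\le Cm,\qquad|x|^{-1}m_0^\sharp\le Cm^{2/3}.
\end{gathered}
\end{equation}
Forces are measured in the norm
$$\|f\|_*=\sup_{t,x}\frac1{m(t,x)}\Big(\frac1\tau\int_{\max\{2t,-1\}}^t|f(t')|_{t,x}^q\,dt'\Big)^{1/q}.$$

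Let $\ep_j=\ep c_jT_j/d_j^2$. This number takes at most $M$ values, each a fixed multiple of $\ep$. Put $\mathsf A_j=\curl_\theta(-\Delta_\theta)^{-1}(\vv_j-\langle\vv_j\rangle)$. On $Q_j^0$ we evaluate the profiles at $\theta=(y_1,y_2)/\ep_j$ and define
$$b^a=c_j\bb_j,\qquad v^a=\bar v+c_jd_j^{-1}\ep_j\curl_y\big[\mathsf A_j(t',y,\theta(y))\big],\qquad p^a=\bar p+\ep_jT_j^{-1}\pp_j .$$
Elsewhere $(b^a,v^a,p^a)=(\bar b,\bar v,\bar p)$. Then $\dv v^a=0$ and $v^a(-1)=0$. By \eqref{el0}, \eqref{input2} and \eqref{pb}, for $n\le2$,
\begin{equation}\label{ab}
\begin{gathered}
|\nabla^nb^a|\le C(\ep|x|)^{-n},\qquad|\nabla^n(v^a-v^e)|\le C(\ep|x|)^{-n}m_0^\sharp,\\
|\partial_t(v^a-v^e)|+|\nabla(p^a+\gamma\varphi_\infty)|\le Cm_0 .
\end{gathered}
\end{equation}
Outside the cubes $Q_j^0$ the factors $\ep^{-n}$ can be omitted.

Insert these fields in \eqref{RS} and apply the chain rule. Let $R_b$ and $R$ be the sums of the terms which carry a positive power of $\ep$ in the density equation and in the momentum equation. For all $\mathcal E$ and $H$,
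\begin{equation}\label{res}
|R_b|\le C\ep|x|^{-1}m_0^\sharp,\qquad R_b=0\ \text{ for }|x|\ge4,\qquad|R|\le C\ep m .
\end{equation}
If $\mathcal E^{\rm new}=\mathcal E$, the other terms cancel by \eqref{cell} and Lemma \ref{Lmac}, except for $H$. In that case
\begin{equation}\label{app}
\partial_tb^a+\ep v^a\cdot\nabla b^a=R_b,\qquad\partial_tv^a+\ep v^a\cdot\nabla v^a+b^a(\nabla p^a-\ep^3\Delta v^a)=H+R .
\end{equation}

Let $\hat b$ be obtained by interpolating between $1$ outside $\Omega_1$ and $b^a$ on $\Omega_2$, with a smooth cutoff in $|x|/(\ep^{1/10}\sqrt\tau)$.

\begin{lemma}\label{Lpr}
For small $\ep$, the following hold with constants independent of $\ep$, $\mathcal E$ and $j$.

{\rm(i)} If $\dv(\hat b\nabla\pi_0)=\dv\mathfrak n$, then $\|\nabla\pi_0\|_*\le C\|\mathfrak n\|_*$.

{\rm(ii)} Every $f\in L^q(Q_j^1)$ has a linear decomposition $f=b^a\nabla\pi_j+Z_j+H_j$, where $\pi_j$ and $Z_j$ are supported in $Q_j^3$, $\dv Z_j=0$, $H_j$ is supported in $Q_j^3\setminus Q_j^2$, and
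$$|\nabla\pi_j|_{Q_j}+|Z_j|_{Q_j}+\sum_{n\le10}d_j^n\|\nabla^nH_j\|_{L^\infty}\le C|f|_{Q_j}.$$
\end{lemma}

\begin{proof}
(i) We claim that $\hat b(t)$ satisfies \eqref{dec} if $D$ is large and $\ep$ is small. Otherwise take counterexamples with $D\to\infty$ and $\ep\to0$, rescaled to $k=1$ and normalized to unit energy. By \eqref{el0}, the profiles $\bb_j$ converge uniformly along a subsequence. We use periodic homogenization \cite{JKO}. The solutions converge weakly to a solution of the equation with the homogenized coefficient $\K$, and their energies converge on interior subdomains. By \eqref{el1}, $\K$ satisfies the hypothesis of Lemma \ref{Lsh}. This is a contradiction. Now (i) follows from the proof of Lemma \ref{Lw} and Minkowski's inequality in time.

(ii) Extend $b^a$ from $Q_j^3$ to $\R^3$ by the constant $c_j$, and solve $\dv(b^a\nabla\pi)=\dv f$. By the choice of $\kappa$, $\|\nabla\pi\|_{L^q}\le C\|f\|_{L^q}$. The function $\pi$ is harmonic outside $Q_j^1$, and we normalize it to have mean zero on $Q_j^3$. Let $\varphi\in C_c^\infty(Q_j^3)$ equal $1$ near $\overline{Q_j^2}$, and put $Z=f-b^a\nabla\pi$. The function $Z\cdot\nabla\varphi$ is smooth and has integral zero. By Bogovski\u\i's construction it equals $\dv Z'$ for a smooth $Z'$ supported in $Q_j^3\setminus Q_j^2$. Take $\pi_j=\varphi\pi$ and $Z_j=\varphi Z-Z'$, and let $H_j$ be the remainder.
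\end{proof}

The main part of the error will be governed by the operator
$$\mathcal Iw=\partial_tw+\ep(v^a\cdot\nabla w-w\cdot\nabla v^a)-\ep^3\hat b\Delta w+\ep^3\nabla\hat b\times\curl w ,$$
which contains no pressure.

\begin{lemma}\label{Lind}
Let $\dv Z=0$ and $\|Z\|_*\le1$. The solution of $\mathcal Iw=Z$, $w(-1)=0$, is divergence-free and satisfies
\begin{gather}
|w|_{t,x}\le Cm^\sharp,\qquad\|\partial_tw+\ep v^a\cdot\nabla w\|_*+\ep^3\|\nabla^2w\|_*\le C,\label{w1}\\
|w|+\ep^{3/2}\sqrt{\Theta'}\,|\nabla w|\le C\ep^{-1/20}(\hx^2/\Theta')^{3/(2q)}m^\sharp.\label{w2}
\end{gather}
In particular, by \eqref{wts},
\begin{equation}\label{w3}
|w|\le C\ep^{-1/20}m^{1/3},\qquad|\nabla w|\le C\ep^{-31/20}\min\{m^{2/3},\ep^{-1/10}\hx m\}.
\end{equation}
\end{lemma}

\begin{proof}
On compact subintervals of $[-1,0)$ this is a uniformly parabolic system with bounded coefficients. So $w$ exists there, and $\mathcal W=\sup|w|_{t,x}/m^\sharp$ is finite there. The function $d=\dv w$ solves $\partial_td+\ep v^a\cdot\nabla d=\ep^3\dv(\hat b\nabla d)$, and hence vanishes.

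Fix $x$, and let $\varphi$ be a radially decreasing cutoff adapted to $B=B(x,\hx/4)$. As $\hx$ decreases in time, we can take $\partial_t\varphi\le0$. Multiply the equation by $\varphi^q|w|^{q-2}w$, integrate, and absorb the term with $\curl w$ in the dissipation. By \eqref{ab} and the inequality $\ep(1+\hx^{-2})\le C\ep^{4/5}/\Theta$, the norm $W=\|\varphi w\|_{L^q}$ satisfies
\begin{equation}\label{Lq}
\frac d{dt}W^2\le\frac{C|x|^2}{(\tau+|x|^2)^2}W^2+CW\|Z\|_{L^q(B)}+\frac{C\ep^{4/5}}\Theta\|w\|_{L^q(B)}^2 .
\end{equation}
The first coefficient has a bounded integral. Hence $W\le C(1+\ep^{2/5}\mathcal W)\hx^{3/q}m^\sharp$, which gives $\mathcal W\le C$.

Next take $S\le C\Theta(t,x)$. Over the time interval $[t-S,t]$, consider the tube of radius $(\ep^3S)^{1/2}$ around a trajectory of $\ep v^a$ near $x$. Follow the trajectory and rescale the tube to unit size. We have $\ep|\nabla v^a|+|\partial_t\hat b|+\ep|v^a\cdot\nabla\hat b|\le C/\Theta$, and the radius is smaller than $\ep\hx$. So the new system has a scalar Lipschitz principal coefficient and bounded lower order coefficients. We may apply the interior $W^{2,1}_q$ estimate \cite{LSU}, after extending $w$ by zero for $t<-1$.

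With $S=\Theta$, we sum over tubes of bounded overlap and use $\Theta(m^\sharp/\Theta)^q\le C\tau m^q$. This gives the second bound in \eqref{w1}. With $S=\Theta'$, we use a single tube and the Sobolev embedding. Passing from the mean over $B$ to the mean over the tube costs the factor $(\hx^2/(\ep^3\Theta'))^{3/(2q)}$. This gives \eqref{w2}.
\end{proof}

\subsection{The proof of Theorem \ref{Th1}}

\emph{Step 1. The given flow.} Let $(u^b,p^b)$ solve the homogeneous Navier--Stokes equations with viscosity $\mu$ and data $u_0$. It is bounded in $H^5$ on a time interval independent of $\mu\le1$ \cite{Kato}. Define $T^*$ and $\ell$ by
$$\mu T^*=\ep^3\ell^2,\qquad g(T^*)^2=\ep|\gamma|\ell .$$
They are absolute multiples of $(\mu/g^2)^{1/3}$ and $(\mu^2/g)^{1/3}$. Rotate the axes so that $-\nabla p_0(x_0)$ points along $\gamma e_1$. We let $(t,x)$ stand for the original time $T^*(t+1)$ and the original point $x_0+T^*(t+1)u_0(x_0)+\ell x$. We write the original velocity as $u_0(x_0)+\ep\ell v/T^*$, and the original pressure as $\ep\ell^2p/(T^*)^2$. This transforms \eqref{INS} into \eqref{RS}.

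The given flow becomes a solution $(1,v^b,p^b)$ of \eqref{RS}. Put $v^\infty=\gamma(t+1)e_1$, $v'=v^b-v^\infty$ and $p'=p^b+\gamma x_1$. Then
\begin{equation}\label{bg}
\partial_tv'+\ep v^b\cdot\nabla v'-\ep^3\Delta v'+\nabla p'=0 .
\end{equation}
As $\mu\to0$ with $\ep$ fixed, $\nabla v'$ and $\nabla^2v'$ tend to zero uniformly, and $\nabla p'$ tends to zero locally uniformly. Since $v'(-1,0)=0$, also $v'/(1+|x|)\to0$ uniformly. We set
$$v^d=v^e+v',\qquad\mathcal Dw=\partial_tw+\ep(v^d\cdot\nabla w-w\cdot\nabla v^d).$$

\emph{Step 2. The fixed point map.} The unknowns are $\mathcal E\in\mathcal X$, forces $f_j$ supported in $Q_j^1$, a force $\mathfrak n$, and a divergence-free field $w^c$ with $w^c(-1)=0$. For $j$ in generation $k$ we require
\begin{gather}
|f_j(t)|_{Q_j}\le\ep^{3/4}\ell_k^{-3}\Psi_*(\tau/\ell_k^2),\qquad\|\mathfrak n\|_*\le\ep^{3/4},\label{set1}\\
\|w^c(t)\|_{H^1}^2+\int_{-1}^t\big(\|\mathcal Dw^c\|_{L^2}^2+\|\nabla^2w^c\|_{L^2}^2\big)\,dt'\le\ep^{24}\tau^{-1/2}.\label{set2}
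\end{gather}
Here $\Psi_*(h)=C_2\Psi(h)\exp\big(C_2\int_h^\infty(1+h')\Psi(h')\,dh'\big)$, with $C_2$ chosen below. This function is comparable to $\Psi$ and satisfies
\begin{equation}\label{volt}
\Psi_*(h)=C_2\Psi(h)\Big(1+\int_h^\infty(1+h')\Psi_*(h')\,dh'\Big).
\end{equation}

The family $\mathcal E$ determines $b^a$. Decompose each $f_j$ by Lemma \ref{Lpr}(ii). Then $H=\sum H_j$ satisfies \eqref{H}, and we obtain $\mathcal E^{\rm new}$, $v^a$, $p^a$, $R$ and $R_b$. With $\pi_0$ from Lemma \ref{Lpr}(i), define
\begin{gather*}
\mathcal Iw=\sum_{j\ge1}Z_j+\mathfrak n-\hat b\nabla\pi_0,\qquad w(-1)=0,\qquad\pi=\sum_{j\ge0}\pi_j,\\
\tilde v=v^a+w,\qquad\tilde p=p^a+\pi,\qquad v=\tilde v+v'+w^c .
\end{gather*}
The field $w$ obeys \eqref{w1}--\eqref{w3} with an additional factor $C\ep^{3/4}$.

Next we solve, in the sense of DiPerna--Lions \cite{DL},
\begin{gather}
\partial_tr+\ep v\cdot\nabla r=-\mathbf 1_{\Omega_2}\big(\ep(v-v^a)\cdot\nabla b^a+R_b\big),\qquad r(-1)=0,\label{req}\\
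\partial_tb+\ep v\cdot\nabla b=0,\qquad b|_{t=0}=(b^a+r)|_{t=0},\label{beq}
\end{gather}
and put $\rho=1/b$. Equation \eqref{beq} is solved backward. In this way the initial density compensates for the deformation which the small generations suffer before they enter $\Omega_2$.

Put
$$\Lambda=2\ep w\cdot\nabla v^a+r\nabla p^a,\qquad\mathfrak c=\ep\big((\tilde v-v^e)\cdot\nabla w^c+w^c\cdot\nabla(\tilde v-v^e)\big),$$
and let $\mathfrak c^\flat=\mathfrak c\min\{1,\ep m/|\mathfrak c|\}$. The new forces are
\begin{align*}
f_j^{\rm new}&=-\mathbf 1_{\Omega_3}\mathbf 1_{Q_j^1}\Lambda,\\
\mathfrak n^{\rm new}&=-\mathbf 1_{\Omega_3}\Big[\Big(1-\sum_j\mathbf 1_{Q_j^1}\Big)\Lambda+R+\mathfrak c^\flat+\ep w\cdot\nabla w\\
&\hspace{25mm}-\ep^3\nabla\hat b\times\curl w+r(\nabla\pi-\ep^3\Delta\tilde v)\Big].
\end{align*}
Finally, $z=(w^c)^{\rm new}$ is the divergence-free solution with zero initial data of
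\begin{equation}\label{core}
\rho(\mathcal Dz+2\ep z\cdot\nabla v^d)-\ep^3\Delta z+\nabla\pi^c=-\mathfrak g_1-\mathfrak g_2-\mathfrak g_3,
\end{equation}
where
\begin{align*}
\mathfrak g_1&=(1-\mathbf 1_{\Omega_3})\big[\rho(\partial_t\tilde v+\ep\tilde v\cdot\nabla\tilde v+\mathfrak c^\flat)-\ep^3\Delta\tilde v+\nabla\tilde p\big],\\
\mathfrak g_2&=\rho\big(\mathfrak c-\mathfrak c^\flat+\ep w^c\cdot\nabla w^c\big),\\
\mathfrak g_3&=(\rho-1)(\partial_tv'+\ep v^b\cdot\nabla v')+\ep\rho\big((\tilde v-v^\infty)\cdot\nabla v'+v'\cdot\nabla\tilde v\big).
\end{align*}

\emph{Step 3. The density.} By \eqref{set2} and Agmon's inequality, $\int_t^0\|w^c\|_{L^\infty}\le C\ep^{12}\sqrt\tau$. For small $\mu$ the same holds for $v'$ on $|x|\le7$. There we also have $|\tilde v|\le Cm^{1/3}$. It follows that a trajectory of $\ep v$ through a point $(t,x)$ with $|x|\le6$ moves by at most $C\ep\hx(t,x)$ between the times $t$ and $0$. In particular, a trajectory which has entered $\Omega_2$ keeps its distance from the origin up to a factor $1+O(\ep)$. A trajectory starting in $\Omega_3$ stays in $\Omega_2$.

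We integrate \eqref{req} along trajectories, using \eqref{ab}, \eqref{res} and $|w|\le C\ep^{7/10}m^{1/3}$. This gives
\begin{equation}\label{rb}
|r|\le C\ep^{7/10}\ \text{ everywhere},\qquad|r|\le C\ep\ \text{ outside the cubes }Q_j^1 .
\end{equation}
For the second bound, note that a trajectory which is outside these cubes has not met any $Q_j^0$ while in $\Omega_2$. Consequently $\eta/2\le\rho\le2/\eta$. Moreover $r=0$ and $\rho=1$ for $|x|\ge5$.

\emph{Step 4. The bounds \eqref{set1} are reproduced.} Let $j$ belong to generation $k$, and put $h=\tau/\ell_k^2$. The cube $Q_j$ meets $\Omega_2$ only when $h\le C\ep^{-1/5}$. On this time interval we repeat the estimate \eqref{Lq}, with a fixed cutoff supported in $Q_j^3$ and equal to $1$ on $Q_j^2$. Only $Z_j$ and $\mathfrak n-\hat b\nabla\pi_0$ act there. The initial value and the last term of \eqref{Lq} are controlled by \eqref{w1}, and gain a positive power of $\ep$. Thus, for small $\ep$,
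$$\ell_k|w(t)|_{Q_j^2}\le C\ep^{3/4}\Big((1+h)^{-3}+\int_h^\infty\Psi_*\,dh'\Big),$$
with $C$ \emph{independent of $C_2$}. Since the flow preserves volume, \eqref{req} then gives
$$(1+h)\ell_k|w(t)|_{Q_j^1}+|r(t)|_{Q_j^1}\le C\ep^{3/4}\Big(1+\int_h^\infty(1+h')\Psi_*\,dh'\Big).$$
By \eqref{ab}, $|f_j^{\rm new}|_{Q_j}$ is at most $C\ell_k^{-3}\Psi(h)$ times the left-hand side. For large $C_2$, the identity \eqref{volt} yields the first bound in \eqref{set1}.

Consider the six terms of $\mathfrak n^{\rm new}$. The first three are at most $C\ep m$, by \eqref{ab}, \eqref{res} and \eqref{rb}. By \eqref{w3}, the next two are at most $C\ep^{9/10}m$ and $C\ep^{11/10}m$. By \eqref{w1}, \eqref{rb} and Lemma \ref{Lpr}, the last one has norm at most $C\ep^{7/10+3/4}$. Hence $\|\mathfrak n^{\rm new}\|_*\le C\ep^{9/10}\le\ep^{3/4}$.

\emph{Step 5. The bound \eqref{set2} is reproduced.} The field $\mathcal Dz$ is divergence-free, and $\nabla v^d$, $\nabla^2v^d$ are bounded. We test \eqref{core} with $\mathcal Dz$. We then use $\frac d{dt}\|z\|_{L^2}\le\|\mathcal Dz\|_{L^2}+C\|z\|_{L^2}$, Gronwall's inequality and the Stokes estimate. The left-hand side of \eqref{set2} for $z$ is then at most
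$$C\ep^{-6}\int_{-1}^t\|\mathfrak g_1+\mathfrak g_2+\mathfrak g_3\|_{L^2}^2\,dt' .$$
This estimate needs no regularity of $\rho$. By the method of continuity it also gives the existence and uniqueness of $z$.

We have $\|\mathfrak g_1\|_*\le C$, and $m\le C\ep^{19}\tau^{-3/2}$ outside $\Omega_3$. Therefore $\int_{-1}^t\|\mathfrak g_1\|^2_{L^2}\le C\ep^{38}\tau^{-1/2}$. Next, $|\mathfrak c|\le C(m^{1/3}|\nabla w^c|+m^{2/3}|w^c|)$. Young's inequality gives
$$|\mathfrak g_2|\le C\ep^{-2}\big(|\nabla w^c|^{3/2}+|w^c|^3\big).$$
By \eqref{set2} and the Gagliardo--Nirenberg inequality on dyadic time intervals, $\int_{-1}^t\|\mathfrak g_2\|_{L^2}^2\le C\ep^{32}\tau^{-1/2}$.

We now fix $\ep$. By \eqref{ab}, \eqref{w2} and \eqref{w3}, the fields $\tilde v-v^\infty$ and $(1+|x|)\nabla\tilde v$ are bounded in $L^2((-1,0)\times\R^3)$, uniformly in the unknowns. By Step 1, $\int_{-1}^0\|\mathfrak g_3\|_{L^2}^2\le\ep^{32}$ for all small $\mu$. The left-hand side of \eqref{set2} for $z$ is thus at most $C\ep^{26}\tau^{-1/2}$, as required.

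\emph{Step 6. Existence of a fixed point.} We keep the topology already chosen for the $\phi_j$. We give $\tilde E_j$, $f_j$, $\mathfrak n$ and $w^c$ the weak topologies of $L^2$ on compact subsets of $\{t<0\}$, and take the product topology. The set of unknowns is convex and metrizable, and all its factors except those of the $\phi_j$ are compact. By \eqref{el0}, \eqref{input2} and \eqref{cell}, $\K$ and $F$ are equicontinuous on compact subintervals of $[-1,0)$, with values in $L^\infty$ and $L^2$. Hence so are the functions $\dot\phi_j^{\rm new}$, and the image of the map is relatively compact.

To check continuity, take a convergent sequence of unknowns. The seeds converge. The solutions of the elements converge in $C_tH^{19}$, by compactness and uniqueness. The fields $H$, $R$, $\nabla p^a$, $\partial_tv^a$ and $\nabla\pi$ depend affinely on weakly convergent quantities, with strongly convergent coefficients. So they converge weakly. By Lemma \ref{Lind}, \eqref{set2} and the Aubin--Lions lemma, $v^a$, $w$ and $w^c$ converge strongly on compact sets together with their gradients. The stability theorem of \cite{DL} gives the strong local convergence of $r$ and $\rho$. Each product in Step 2 has at most one factor which converges only weakly, and $\mathfrak c$ converges strongly. We can therefore pass to the limit in all the definitions.

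The Schauder--Tychonoff theorem now provides a fixed point.

\emph{Step 7. The fixed point is a solution.} At a fixed point \eqref{app} holds. By \eqref{req}, $b^a+r$ is constant along trajectories in $\Omega_2$. By Step 3 and \eqref{beq}, $b=b^a+r$ on $\Omega_3$. On this set we also have
$$\mathcal Iw+b^a\nabla\pi+H=\sum_jf_j+\mathfrak n .$$
Adding \eqref{app} and inserting the definitions of $f_j^{\rm new}$ and $\mathfrak n^{\rm new}$, we find
$$\partial_t\tilde v+\ep\tilde v\cdot\nabla\tilde v+\mathfrak c^\flat+b(\nabla\tilde p-\ep^3\Delta\tilde v)=0\qquad\text{on }\Omega_3 .$$
So the factor $1-\mathbf 1_{\Omega_3}$ can be dropped from $\mathfrak g_1$. The sum of \eqref{core} and \eqref{bg} then reads
$$\rho(\partial_tv+\ep v\cdot\nabla v)-\ep^3\Delta v+\nabla(\tilde p+p'+\pi^c)=0 .$$
Together with \eqref{beq}, this is \eqref{RS}. Moreover $v(-1)=v^b(-1)$, so the initial velocity in the original variables is exactly $u_0$. Step 3 gives the asserted properties of $\rho_0$.

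\emph{Step 8. The rate of blowup.} We have $\|m(t)\|_{L^2}^2\le C\tau^{-3/2}$. Put $\hat v=v-v^b$. By \eqref{ab}, Lemma \ref{Lind} and \eqref{set2}, with constants now depending on $\ep$ and $\mu$,
$$\int_{-1}^t\big(\|\partial_t\hat v\|_{L^2}^2+\|\nabla^2\hat v\|_{L^2}^2\big)\,dt'\le C\tau^{-1/2}.$$
Since $\hat v(-1)=0$, it follows that $\|\nabla\hat v(t)\|_{L^2}^2\le C\tau^{-1/2}$. Hence the solution is strong and satisfies the upper bound of the theorem.

Let $\ell_{k+1}^2\le\tau\le\ell_k^2$. On the $k$-th belt, $v^a=-\bar b\nabla\int_{-1}^t\bar p$ and $\bar b\ge1$. By \eqref{unit}, the mean of $|v^a|$ over this belt is at least $c/\ell_k$, with $c$ independent of $\ep$. By \eqref{w3}, \eqref{set2} and Step 1, the mean of $|v-v^a|$ is at most $C\ep^{7/10}/\ell_k$, with $C$ independent of $\ep$. As $\ep$ is small, the mean of $|v|$ over a set of volume $c\tau^{3/2}$ is at least $c\tau^{-1/2}$. In the original variables, for $t$ close to $T^*$, this gives
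$$\|u(t)\|_{L^\infty}\ge c(T^*-t)^{-1/2},\qquad\|\nabla u(t)\|_{L^2}\ge c\|u(t)\|_{L^6}\ge c(T^*-t)^{-1/4}.$$
The proof of Theorem \ref{Th1} is complete. \qed

\appendix
\section{The proof of Lemma \ref{Lsp}}\label{App}

\emph{Proof of (i) and (ii).} The component $w_3$ and the $\theta_1$-average of $w$ grow at most polynomially. The fields $r$ and $\xi$ are obtained from $w$ by solving transport equations whose flows grow polynomially. So it suffices to study the vorticity $\omega=\partial_1w_2-\partial_2w_1$ on the nonzero frequencies in $\theta_1$. It satisfies
$$(\partial_t+\partial_1)\omega=\kappa\mathcal L\omega+b_*'\partial_1\pp,\qquad\mathcal L=-\sin\theta_2\,\partial_1\mathcal H,\qquad\mathcal H=1+\Delta_\theta^{-1},$$
where $\dv_\theta(b_*\nabla_\theta\pp)=-2b_*'\partial_1w_2$. The map $\omega\mapsto b_*'\partial_1\pp$ has norm $O(\kappa^2)$ from $H^l$ to $H^{l+1}$.

The flow of $\mathcal L$ preserves $\langle\omega\mathcal H\omega\rangle$. On frequencies of modulus at least $\frac32$ we have $\mathcal H\ge\frac59$. So there the growth rate in $L^2$ of the full equation is $O(\kappa^2)$.

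On the frequency $\frac34$, split $\omega$ into its even and its odd frequencies in $\theta_2$. Then
$$\mathcal L=\begin{pmatrix}0&J\mathcal H_o\\-J^*\mathcal H_e&0\end{pmatrix},$$
where $J$ is multiplication by $-\frac{3i}4\sin\theta_2$. The operator $J$ has dense range, $\mathcal H_o$ is positive definite, and $\mathcal H_e$ has exactly one negative direction. The operator $-J^*\mathcal H_eJ\mathcal H_o$ is self-adjoint for the scalar product defined by $\mathcal H_o$. Its positive spectrum therefore consists of one simple eigenvalue $\sigma_0^2$. The other diagonal block of $\mathcal L^2$ has the same nonzero spectrum, with the same multiplicities. Since $\mathcal L$ is similar to $-\mathcal L$, its spectrum off the imaginary axis consists of the simple eigenvalues $\pm\sigma_0$.

By the perturbation theory of bounded operators, for small $\kappa$ the full operator on this frequency has a simple eigenvalue with real part $\sigma=\kappa\sigma_0+O(\kappa^2)$. The rest of its spectrum has real part less than $\sigma/4$. These growth bounds pass from $L^2$ to $H^l$ by induction and Duhamel's formula. Indeed, the flow of $-b_*\partial_1$ grows polynomially in $H^l$, and the other terms gain a derivative. The symmetry $(t,\theta_1)\mapsto(-t,-\theta_1)$ gives the statement backward in time.

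\emph{Proof of (iii).} For $\bb=b_*+r$ with $\langle r\rangle=0$, and for $G=0$, we have exactly
$$1-\K_{11}=\langle\bb|\nabla_\theta h|^2\rangle,\quad\text{where }\dv_\theta(\bb\nabla_\theta h)=\partial_1r,\qquad-F\cdot e_1=\langle r\,\partial_1\pp\rangle .$$
Consider an unstable mode. Write $\mathbb P=\mathbb P_{b_*}$, which is an orthogonal projection for $(\cdot,\cdot)$. We have $\zeta=w-re_1$, and so $\dv_\theta\zeta=-\partial_1r$. The two quadratic parts are therefore
$$A_*=\|\zeta-\mathbb P\zeta\|^2,\qquad\langle r\,\partial_1\pp\rangle=-\langle\zeta\cdot\nabla_\theta\pp\rangle=\frac12\frac d{dt}\|\zeta\|^2=\sigma\|\zeta\|^2 .$$
Thus $A_*+B_*=\frac12\|\zeta\|^2$. By \eqref{jac} and \eqref{conv},
$$(\xi,\mathbb P\zeta)=(\xi,\zeta)=\sigma\|\xi\|^2,\qquad\|\zeta\|^2=2\sigma^2\|\xi\|^2 .$$
It follows that
$$B_*=\|\mathbb P\zeta\|^2-\sigma^2\|\xi\|^2=\|\mathbb P\zeta-\sigma\xi\|^2 .$$

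It remains to exclude $B_*=0$. If $c$ is the speed of the mode, then $\zeta=\sigma\xi+(b_*-c)\partial_1\xi$. So $B_*=0$ would mean that $\beta\xi$ is curl-free, where $\beta=1-c/b_*$. Write the stream function of $\xi$ as ${\rm Re}(f(\theta_2)e^{3i\theta_1/4})$. Then
$$(\beta f')'=\tfrac9{16}\beta f .$$
Multiply by $\bar f$ and integrate between consecutive zeros of $\beta$, or over the whole circle if $\beta$ has no zero. We get $\int|\beta|(|f'|^2+\frac9{16}|f|^2)=0$. Hence $\xi=0$, a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{AB} L. Alp\"oge, T. Buckmaster, announcement of finite time blowup for the unforced Navier--Stokes equations (2026), as reported in \cite[Section 1.3]{LR}.

\bibitem{BP} L. Borcea, G. Papanicolaou, Network approximation for transport properties of high contrast materials, SIAM J. Appl. Math. 58 (1998), 501--539.

\bibitem{CK} H. J. Choe, H. Kim, Strong solutions of the Navier--Stokes equations for nonhomogeneous incompressible fluids, Comm. Partial Differential Equations 28 (2003), 1183--1201.

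\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente, L. Mart\'inez-Zoroa, Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}$ force, arXiv:2605.29866.

\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, arXiv:2309.08495.

\bibitem{CSV} T. Crin-Barat, S. \v Skondri\'c, A. Violini, Relative energy method for weak-strong uniqueness of the inhomogeneous Navier--Stokes equations, arXiv:2404.12858.

\bibitem{DM1} R. Danchin, P. B. Mucha, Incompressible flows with piecewise constant density, Arch. Ration. Mech. Anal. 207 (2013), 991--1023.

\bibitem{DM2} R. Danchin, P. B. Mucha, The incompressible Navier--Stokes equations in vacuum, Comm. Pure Appl. Math. 72 (2019), 1351--1385.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

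\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{HSWZ} T. Hao, F. Shao, D. Wei, Z. Zhang, Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density, arXiv:2406.19907.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov, O. A. Oleinik, Homogenization of Differential Operators and Integral Functionals, Springer, 1994.

\bibitem{Kato} T. Kato, Nonstationary flows of viscous and ideal fluids in $\R^3$, J. Funct. Anal. 9 (1972), 296--305.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.

\bibitem{LR} Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{Lions} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 1, Oxford University Press, 1996.

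\bibitem{LM} P.-L. Lions, N. Masmoudi, Homogenization of the Euler system in a 2D porous medium, J. Math. Pures Appl. 84 (2005), 1--20.

\bibitem{LSW} W. Littman, G. Stampacchia, H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.

\bibitem{MS} L. D. Meshalkin, Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, J. Appl. Math. Mech. 25 (1961), 1700--1705.

\bibitem{Mi} G. Misio{\l}ek, Stability of flows of ideal fluids and the geometry of the group of diffeomorphisms, Indiana Univ. Math. J. 42 (1993), 215--235.

\bibitem{OAI} OpenAI, Finite time blowup for Navier--Stokes, preprint, 2026.

\bibitem{PZZ} M. Paicu, P. Zhang, Z. Zhang, Global unique solvability of inhomogeneous Navier--Stokes equations with bounded density, Comm. Partial Differential Equations 38 (2013), 1208--1234.

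\bibitem{Tao} T. Tao, Finite time blowup for an averaged three-dimensional Navier--Stokes equation, J. Amer. Math. Soc. 29 (2016), 601--674.

\bibitem{UY} M. R. Ukhovskii, V. I. Yudovich, Axially symmetric flows of ideal and viscous fluids filling the whole space, J. Appl. Math. Mech. 32 (1968), 52--61.

\bibitem{WY} D. Wang, Z. Ye, Global existence and exponential decay of strong solutions for the inhomogeneous incompressible Navier--Stokes equations with vacuum, arXiv:1806.04464.

\end{thebibliography}
\end{document}
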